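\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\newcommand{\1}{\mathbf 1}
\newcommand{\bg}{\bar g}
\newcommand{\bk}{\mathbf k}
\newcommand{\bn}{\mathbf n}
\newcommand{\ba}{\mathbf a}
\newcommand{\Cc}{\mathsf C}
\newcommand{\hh}{\mathsf h}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\bom}{\boldsymbol\omega}
\newcommand{\bmu}{\boldsymbol\mu}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1}}

\title[Exact free energy of affine Coulomb gases]{Exact Free Energy of the Two-Dimensional Coulomb Gases of Classical Non-Simply-Laced Affine Type}
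\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the free energy of the planar Coulomb gases whose charges are the simple roots of an affine root system of type $B_r^{(1)}$, $C_r^{(1)}$, $A_{2r}^{(2)}$, $A_{2r-1}^{(2)}$ or $D_{r+1}^{(2)}$, in every rank and at every temperature above collapse. This proves the Bethe ansatz prediction for the corresponding affine Toda theories at imaginary coupling. The proof rests on an exact formula at finite particle number, which lets us exchange the temperature of the gas with an angle of its container.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{General setting}
A planar Coulomb gas with $r+1$ species of point particles is given by charges $e_0,\dots,e_r\in\R^r$, into which we absorb the inverse temperature. With $k_i$ particles of species $i$ and activities $z_i(x)\ge0$, its partition function is
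\begin{equation}\label{defZ}
Z_{\bk}[z]:=\frac1{k_0!\cdots k_r!}\int\prod_{a<b}|x_a-x_b|^{2e_a\cdot e_b}\prod_a z_a(x_a)\,d^2x_a ,
\end{equation}
where $e_a$ and $z_a$ are the charge and activity of particle $a$. The case $r=1$ is the two-component plasma. For the symmetric plasma, the free energy exists \cite{Fr,GP}, and Lebl\'e, Serfaty and Zeitouni \cite{LSZ} identified it as the infimum of a functional on point processes. That description does not give its value.

A closed formula is expected whenever the $e_i$ are the simple roots of an affine root system. The gas is then the expansion of an affine Toda field theory at imaginary coupling, which is believed to be integrable. The formula was obtained for sine-Gordon by Zamolodchikov \cite{Za}, for the Bullough--Dodd and simply-laced theories in \cite{Fa,FLZZ}, and for the non-simply-laced ones by Ahn, Baseilhac, Fateev, Kim and Rim \cite{ABFKR}. \v Samaj and Trav\v enec \cite{ST,Sa} translated the rank one cases into the thermodynamics of two-component plasmas. These derivations use the Bethe ansatz and are not proofs. For rigorous exact results at the free fermion point of sine-Gordon, see \cite{BW}. In general the set of charges is not symmetric under $e\mapsto-e$. The field representation of the gas then has a complex action, and the usual correlation inequalities are unavailable.

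\subsection{Main result}
Let $\gamma(x):=\Gamma(x)/\Gamma(1-x)$, $g\in(0,1)$ and $\bg:=1-g$. In an orthonormal basis, put $e_i=\sqrt g(\varepsilon_i-\varepsilon_{i+1})$ for $0<i<r$. The two \emph{ends} of the chain are short (S), long (L) or a fork (F):
\[
\frac{e_0}{\sqrt g}=-\varepsilon_1\ (\mathrm S),\quad-2\varepsilon_1\ (\mathrm L),\quad-\varepsilon_1-\varepsilon_2\ (\mathrm F);\qquad
\frac{e_r}{\sqrt g}=\varepsilon_r\ (\mathrm S),\quad2\varepsilon_r\ (\mathrm L).
\]
Let $n_i=2$, except that $n_i=1$ at a long end and $n_0=n_1=1$ at a fork. Then $\sum n_ie_i=0$. We write $Z_N:=Z_{N\bn}$ for the neutral partition function, and
\[
t_i:=1-\tfrac12|e_i|^2,\qquad H:=\sum_in_it_i .
\]
We consider the following five families.
\[
\begin{array}{c|c|c|c|c|c}
\text{type}&\text{ends}&\text{rank}&\text{range}&H&\kappa\\ \hline
D_{r+1}^{(2)}&\mathrm{SS}&r\ge1&g<1&2r\bg+2&2\bg\\
B_r^{(1)}&\mathrm{FS}&r\ge2&g<1&(2r-1)\bg+1&2\bg\\
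A_{2r}^{(2)}&\mathrm{LS}&r\ge1&g<1/2&(2r+1)\bg&1\\
A_{2r-1}^{(2)}&\mathrm{FL}&r\ge2&g<1/2&(2r-1)\bg-g&1\\
C_r^{(1)}&\mathrm{LL}&r\ge2&g<1/2&2r\bg-2g&2g
\end{array}
\]
In the stated range $t_i>0$ and $H>1$. Beyond it, two particles of adjacent species collapse and $Z_N=\infty$.

\begin{theo}\label{main}
For each of these gases, each $g$ in its range, and each bounded open set $\Omega\neq\emptyset$ with negligible boundary,
\[
\log Z_N[\1_\Omega]=HN\log\frac{e\,p_*|\Omega|}{HN}+o(N),
\]
where
\begin{equation}\label{pstar}
p_*:=\frac1{2\pi}\,\frac{\gamma(g/H)\,\gamma(\bg/H)}{\gamma(1/H)}\Big(4^\kappa\prod_{i=0}^r\big(\pi\gamma(t_i)\big)^{n_i}\Big)^{1/H}.
\end{equation}
\end{theo}

Equivalently, the pressure at constant activities is $p_*\prod z_i^{n_i/H}$. For $B_r^{(1)}$ and $C_r^{(1)}$ this is \cite[(5), (6), (38)]{ABFKR} at $b^2=-g$. The simply-laced types of higher rank and the exceptional types are not treated here. Rank one gives the two plasmas of \cite{ST,Sa}.

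\begin{coro}\label{plasma}
Let $Q\in\{1,2\}$ and $0<\beta<2/Q$. For $N$ charges $+Q$ and $QN$ charges $-1$ in the unit square,
\[
\log\int\prod_{a<b}|x_a-x_b|^{\beta q_aq_b}\prod_a d^2x_a=\frac{\beta Q(Q+1)}4N\log N+\Big(h\log\frac{e\,p_Q}{h}+Q\log Q-Q-1\Big)N+o(N),
\]
where $h=(Q+1)(1-\beta Q/4)$, $\xi=\beta Q/(4-\beta Q)$ and
\[
p_1=\frac{\gamma(\frac\xi2)}{\pi\gamma(\frac{1+\xi}2)}\big[\pi\gamma(1-\tfrac\beta4)\big]^{1+\xi},\qquad
p_2=\frac{\gamma(\frac13)\gamma(\frac\xi3)}{2\pi\gamma(\frac{1+\xi}3)}\big[4\pi^3\gamma(1-\beta)\gamma(1-\tfrac\beta4)^2\big]^{\frac{1+\xi}3}.
\]
\end{coro}

Theorem \ref{main} comes from an identity at finite $N$. Let $\hat G:=\{\nu=\frac m2+is:m\in\Z,\ s\in\R\}$, with the measure $\sum_m\int\frac{ds}{2\pi}$, and
\[
\Gamma(a|\nu):=\frac{\Gamma(a+is+|m|/2)}{\Gamma(1-a-is+|m|/2)} .
\]
For a triple $\ba=(a_1,a_2,a_3)$ of positive numbers with sum $1$, put
\[
K(\nu):=|\nu|^2\prod_{j=1}^3|\Gamma(a_j|\nu)|^2,\qquad c:=\prod_{j=1}^3\gamma(a_j).
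\]
The \emph{dual gas} with even weight $W$ has the partition function
\begin{equation}\label{defY}
Y_N[\ba,W]:=\frac{c^N}{2^NN!}\int_{\hat G^N}\prod_{i<j}K(\nu_i-\nu_j)K(\nu_i+\nu_j)\prod_jW(\nu_j)\,d\nu_j .
\end{equation}

\begin{theo}\label{exact}
Take a gas as in Theorem \ref{main}. Let $\ell=g$ if its right end is short and $\ell=\bg$ if it is long. For $0<a<\ell$, let
\begin{equation}\label{cone}
z_i(x)=\frac{|x|^{-2t_i}}\pi\quad(i<r),\qquad z_r(x)=\frac{|x|^{-2t_r}}\pi\Big(\frac{|x|^{2a}}{|1-x|^{2\ell}}\Big)^{1/n_r}.
\end{equation}
Then for every $N$,
\[
Z_N[z]=Y_N[(1-\ell,\,a,\,\ell-a),W],
\]
with $W$ given by \eqref{defW}. This weight is continuous, positive for $\nu\ne0$, and
\[
W(\nu)\sim W_\infty|\nu|^{-2H}\quad(\nu\to\infty),\qquad W_\infty=4^\kappa\prod_i\gamma(t_i)^{n_i}.
\]
Near $0$ it is comparable to $1$ in type $\mathrm{SS}$, and to $|\nu|^2$ in the other types.
\end{theo}

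\subsection{Interpretation and method}\mbox{}

\para{Exchanging temperature and geometry.}
The activities \eqref{cone} describe a gas on a flat sphere with three conical points, two of which have angles $2\pi a/H$ and $2\pi(\ell-a)/H$. Its free energy depends on these angles only through the area. The dual gas, however, is symmetric in the three entries of $\ba$, and the first entry is the temperature. Exchanging two entries therefore compares our gas with one of much larger rank, which has the same $H$ and is close to collapse. Changing the container of that second gas leads to $\ba=(\ep,\ep,1-2\ep)$. As $\ep\to0$, the dual gas behaves like a one-dimensional log-gas at inverse temperature $2$, and its free energy can be computed. No screening or uniqueness property of the Gibbs state is needed.

\para{Origin of the tools.}
The algebraic input is the duality of Baseilhac and Fateev \cite{BF}. With it we diagonalize the kernel that couples neighbouring species. This follows the Baxter operator method for real Sutherland and Ruijsenaars systems \cite{HR,BDKK}; over $\mathbb C$, the two-body spectral theory is in \cite{MN}. Lemma \ref{refl} is a case of an identity of Fateev and Litvinov \cite{FL}, and Lemma \ref{ends} is an analogue of the Littlewood-type integrals of Rains \cite{Ra}. The shape of \eqref{defY} was suggested by mirror symmetry for quiver gauge theories \cite{KWY} and by the instanton integrals of \cite{MNS}. The thermodynamic limit uses the packing argument of Lebowitz and Lieb \cite{LL}, and averaging over tilings in the spirit of \cite{GS}. The optimal profile of the dual gas is the curve of \cite{LS,VK}.

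\para{Plan of the paper.}
Section \ref{secprel} collects notation and preliminary facts. Section \ref{secconc} deduces Theorem \ref{main} from Theorem \ref{exact} and two propositions whose proofs are postponed. Sections \ref{secsuth} and \ref{secexact} prove Theorem \ref{exact}. Section \ref{secthermo} treats the thermodynamic limit, and Section \ref{secdual} the dual gas.

\section{Definitions, notation, and preliminary results}\label{secprel}
\subsection{General notation}
We equip $G:=\mathbb C^*$ with the Haar measure $dx=d^2x/(\pi|x|^2)$. Its characters are $\chi_\nu(x)=|x|^{2is}(x/|x|)^m$ for $\nu\in\hat G$, and the measure on $\hat G$ is the dual one. Functions on $G^M$ are symmetric. On $G^M$ and $\hat G^M$, the symbols $dx$ and $d\la$ denote the product measure \emph{divided by $M!$}. For tuples $x,y$, we put $\chi_\nu(x)=\prod_j\chi_\nu(x_j)$, $\chi_\nu(x/y)=\chi_\nu(x)/\chi_\nu(y)$ and $V(x)=\prod_{i<j}(x_i-x_j)$. With $D(x_1,x_2):=|x_1-x_2|^2/|x_1x_2|$, let
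\[
\Delta(x):=\prod_{i<j}D(x_i,x_j),\qquad\Pi(x,y):=\prod_{i,j}D(x_i,y_j),\qquad\Cc(x,y):=\frac{\Delta(x)\Delta(y)}{\Pi(x,y)}.
\]
For real $a$ we have $|\Gamma(a|\nu)|\sim|\nu|^{2a-1}$ at infinity. Also $\Gamma(a|\nu)\Gamma(1-a|{-\nu})=1$ and $|\Gamma(0|\nu)|=1/|\nu|$. The complex beta integral reads
\begin{equation}\label{beta}
\int_G\frac{|x|^{2a}\chi_\nu(x)}{|1-x|^{2\ell}}\,dx=\gamma(1-\ell)\Gamma(a|\nu)\Gamma(\ell-a|{-\nu})=:B_{\ell,a}(\nu),\qquad0<a<\ell<1.
\end{equation}
We set
\[
k_g:=B_{g,g/2}>0,\qquad\omega_g(\nu):=\gamma(\bg)^2|\Gamma(g|\nu)|^2=\frac1{\omega_{\bg}(\nu)},\qquad\mu_g(\nu):=\frac{|\nu|^2}{\omega_g(\nu)}.
\]
For $\la\in\hat G^M$, $\bom_g(\la)$ and $\bmu_g(\la)$ are the products of $\omega_g(\la_i-\la_j)$ and $\mu_g(\la_i-\la_j)$ over $i<j$.

\subsection{Convergence of Coulomb integrals}
We use the standard power counting criterion. It follows by blowing up the diagonals, after which the integrand is locally a monomial.

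\begin{lem}\label{power}
Fix some of the points $x_a\in G$ at distinct positions, and integrate $\prod_{a<b}D(x_a,x_b)^{c_{ab}}\prod_a|x_a|^{2\sigma_a}$ over the others. The integral converges if and only if
\begin{enumerate}
\item[(i)] $|S|-1+\sum_{a<b\in S}c_{ab}>0$ for each set $S$ of at least two points, at most one of them fixed;
\item[(ii)] $\sum_{a\in S,\,b\notin S}c_{ab}+2|\sum_{a\in S}\sigma_a|<0$ for each nonempty set $S$ of integrated points.
\end{enumerate}
In that case it is continuous in the fixed points.
\end{lem}

Suppose $c_{ab}=e_a\cdot e_b$. The first sum in (ii) is then $e_S\cdot e_{\rm tot}-|e_S|^2$, where $e_S$ is the charge of $S$ and $e_{\rm tot}$ the total charge. If $S$ has $k_i$ particles of species $i$, condition (i) reads $\sigma(\bk)>1$, where
\[
\sigma(\bk):=\sum_ik_it_i+\tfrac12|e_\bk|^2,\qquad e_\bk:=\sum_ik_ie_i .
\]

\begin{lem}\label{stab}
For each of our gases there is $\eta>0$ such that $\sigma(\bk)\ge1+\eta(|\bk|-1)$ for all $\bk\neq0$. The same holds for a chain of charges $\sqrt g(\varepsilon_i-\varepsilon_{i+1})$ with $0<g<1$.
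\end{lem}
\begin{proof}
Let $e_i$ be the shortest charge present. Then $|e_\bk|^2$ is an integer multiple of $|e_i|^2$. So if $e_\bk\ne0$, we get $\sigma(\bk)\ge1+(|\bk|-1)\min_jt_j$. If $e_\bk=0$, then $\bk$ is a multiple of $\bn$, or of $\bn/2$ in type SS. We then use $H>1$, respectively $H>2$.
\end{proof}

\subsection{The Baseilhac--Fateev duality}
The next identity is from \cite{BF}. A proof that allows characters is in \cite[Section 6]{DM}. We take $0$ as one of the marked points and write the result on $G$.

\begin{lem}\label{BF}
Let $x_1,\dots,x_{n+n'}\in G$ be distinct and $g_j\in(0,1)$. Assume that $b:=\frac12(\sum g_j-n+1)\in(0,1)$. Then
\begin{multline*}
\int_{G^n}\Delta(y)\prod_j\Pi(y,x_j)^{-g_j}\chi_\nu(y)\,dy=|\Gamma(b|\nu)|^2\chi_\nu(x)\prod_j\gamma(1-g_j)\prod_{i<j}D(x_i,x_j)^{1-g_i-g_j}\\
\times\int_{G^{n'}}\Delta(y)\prod_j\Pi(y,x_j)^{g_j-1}\chi_{-\nu}(y)\,dy .
\end{multline*}
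\end{lem}

\section{Study of the partition function and main conclusions}\label{secconc}
The first ingredient is a local density approximation. Put $\zeta:=\prod_iz_i^{n_i/H}$.

\begin{prop}\label{lda}
For each gas there is $p\in(0,\infty)$ with the following property. Both for $z_i=\1_\Omega$ and for the activities \eqref{cone}, $Z_N[z]$ is finite and
\[
\lim_{N\to\infty}N\,Z_N[z]^{1/HN}=\frac{e\,p}H\int\zeta\,d^2x .
\]
\end{prop}

The second concerns the dual gas. Call $W$ \emph{normalized} if it is even, bounded, continuous and positive away from $0$, and $W\sim|\nu|^{-2H}$ at infinity.

\begin{prop}\label{dual}
Let $H>1$. There is a finite $U(\ba,H)$ such that for every normalized $W$,
\[
\frac{eH}{2a_1a_2a_3}\le\liminf_{N\to\infty}N\,Y_N[\ba,W]^{1/HN}\le\limsup_{N\to\infty}N\,Y_N[\ba,W]^{1/HN}\le U(\ba,H).
\]
Moreover $U((\ep,\ep,1-2\ep),H)\sim eH/(2\ep^2)$ as $\ep\to0$.
\end{prop}

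\begin{lem}\label{robust}
If $W,W'$ are normalized and $W'/W$ is bounded above and below, then $(Y_N[\ba,W']/Y_N[\ba,W])^{1/N}\to1$.
\end{lem}
\begin{proof}
By H\"older's inequality, $Y_N[W']\le Y_N[W]^{1-1/M}Y_N[W(W'/W)^M]^{1/M}$. The last weight is normalized. Apply Proposition \ref{dual}, let $M\to\infty$, and then exchange $W$ and $W'$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
We must show that $p=p_*$. For the activities \eqref{cone}, formula \eqref{beta} gives
\[
\int\zeta=\pi^{1-\sum n_i/H}\,\frac{\gamma(a/H)\gamma((\ell-a)/H)}{\gamma(\ell/H)} .
\]
Since $\{\ell,1-\ell\}=\{g,\bg\}$, Theorem \ref{exact} and Proposition \ref{lda} yield, for $\ba=(1-\ell,a,\ell-a)$,
\begin{equation}\label{key}
\lim_{N\to\infty}N\,Y_N[\ba,W/W_\infty]^{1/HN}=\frac p{p_*}\,\Phi(\ba),\qquad\Phi(\ba):=\frac e{2H}\,\frac{\prod_j\gamma(a_j/H)}{\gamma(1/H)} .
\end{equation}

We introduce an auxiliary gas of large rank $r'$ and coupling $g'=1-\ep$, with the same $H$. It has type FS and $\ep=(H-1)/(2r'-1)$, unless the given gas has type SS. In that case it has type SS and $\ep=(H-2)/(2r')$. Let $p',p_*'$ be its constants.

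Apply \eqref{key} to the given gas with $a=\ep$, and to the auxiliary gas with $a=1-\ell$. The triples are $(1-\ell,\ep,\ell-\ep)$ and $(\ep,1-\ell,\ell-\ep)$, so they define the same $K$, $c$ and $\Phi$. The two weights have the same order at $0$. By Lemma \ref{robust} the left-hand sides agree, hence $p/p_*=p'/p'_*$.

Now apply \eqref{key} to the auxiliary gas with $a=\ep$. As $r'\to\infty$ we have $\Phi(\ep,\ep,1-2\ep)\sim eH/(2\ep^2)$, so $p'/p_*'\to1$ by Proposition \ref{dual}. Since $p/p_*$ does not depend on $r'$, it equals $1$.\qed

\subsection{Proof of Corollary \ref{plasma}}
Take $r=1$ and $g=\beta/2$, in type SS if $Q=1$ and in type LS if $Q=2$, and use Stirling's formula. For $Q=2$, \eqref{pstar} is $p_2$. For $Q=1$ it reduces to $p_1$ by the identity $\gamma(2x)=2^{4x-1}\gamma(x)\gamma(x+\frac12)$. In that case Theorem \ref{main} covers even $N$, which suffices because the limit exists by \cite{GP}.\qed

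\section{The Sutherland transform over the complex numbers}\label{secsuth}
In this section $g\in(0,1)$ is arbitrary.

\subsection{Eigenfunctions}
Let $Q^g(\nu)$ and $\Lambda^g(\nu)$ be the integral operators with kernel $\Cc(x,y)^g\chi_\nu(x/y)$. Here $x\in G^M$, while $y\in G^M$ for $Q^g$ and $y\in G^{M-1}$ for $\Lambda^g$. Define
\[
\psi^g_\la:=\Lambda^g(\la_M)\cdots\Lambda^g(\la_1)1,\qquad\la\in\hat G^M .
\]
By Lemmas \ref{power} and \ref{stab}, the integral converges on the set $G^M_{\rm reg}$ of tuples of distinct points. Clearly $|\psi^g_\la|\le\psi^g_0$, $\overline{\psi^g_\la}=\psi^g_{-\la}$, and $\chi_\nu\psi^g_\la=\psi^g_{(\la_1+\nu,\dots,\la_M+\nu)}$. In the integral identities below, Fubini's theorem is justified by doing the same computation with trivial characters, where all integrands are positive.

\begin{lem}\label{eigen}
The function $\psi^g_\la$ is symmetric in $\la$, and
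\[
\psi_\la^g=\bom_g(\la)\psi_\la^{\bg},\qquad Q^g(\nu)\psi^g_\la=\prod_jk_g(\la_j-\nu)\,\psi^g_\la .
\]
\end{lem}
\begin{proof}
Apply Lemma \ref{BF} to the middle variables of a composition of two kernels, first with $b=g/2$ and then with $b=g$. This gives
\begin{align*}
Q^g(\nu)\Lambda^{\bg}(\nu')&=k_g(\nu'-\nu)\,\Lambda^{\bg}(\nu')Q^g(\nu),\\
\Lambda^g(\nu)\Lambda^{\bg}(\nu')&=\omega_g(\nu-\nu')\,\Lambda^{\bg}(\nu')\Lambda^g(\nu).
\end{align*}
By induction on $M$, the second relation gives $\psi^g_\la=\bom_g(\la)\psi^{\bg}_{(\la_M,\la_1,\dots,\la_{M-1})}$. The left side is symmetric in $\la_1,\dots,\la_{M-1}$, and the right side in $\la_M,\la_1,\dots,\la_{M-2}$. This proves the symmetry for $M\ge3$. For $M=2$, substitute $y\mapsto x_1x_2/y$. The first relation gives the eigenvalue.
\end{proof}

In particular $Q:=Q^g(0)$ is bounded on $L^2(G^M)$, by the Schur test with $\psi_0^g$.

We also need the Sekiguchi operators, with $\partial_j=\partial/\partial x_j$:
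\[
\cH_M(z):=V^{g-1}\sum_{w\in S_M}\operatorname{sgn}(w)\prod_{j=1}^Mx_{w(j)}^{M-j}\big(x_{w(j)}\partial_{w(j)}+(M-j)g+z\big)\,V^{-g}.
\]
For $y\in G^{M-1}$ we have $\Cc(x,y)=|\mathsf c|^2$, where
\[
\mathsf c:=V(x)V(y)\prod_j\frac{y_j}{P(y_j)},\qquad P(y):=\prod_i(y-x_i).
\]
If $P_\mu$ is a Jack polynomial of parameter $1/g$, then $V^gP_\mu$ is an eigenfunction of $\cH_M(z)$ with eigenvalue $\prod_j(\mu_j+(M-j)g+z)$ \cite[VI.3, Ex.\ 3]{Ma}. The orthogonality and the Cauchy identity for Jack polynomials \cite[VI.10]{Ma} then give
\begin{equation}\label{jack}
\cH_M(z)^{\sf t}=(-1)^M\cH_M(-z),\qquad\cH^x_M(z)\,\mathsf c^g=z\,\cH^y_{M-1}(z)^{\sf t}\,\mathsf c^g ,
\end{equation}
where $\sf t$ is transposition with respect to $\prod dx_j/x_j$.

\begin{lem}\label{diff}
In the sense of distributions on $G^M_{\rm reg}$, we have $\cH_M(z)\psi^g_\la=\prod(z+\la_j)\psi^g_\la$. The conjugate operator $\bar\cH_M(z)$ has the eigenvalue $\prod(z-\bar\la_j)$.
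\end{lem}
\begin{proof}
Write $\psi_\la^g=\int F\tilde F$, the integral being over all the variables $Y$, with $F$ multivalued holomorphic and $\tilde F$ antiholomorphic. By \eqref{jack},
\[
\Big(\cH_M(z)-\prod(z+\la_j)\Big)F=\sum_aY_a\partial_{Y_a}(R_aF).
\]
The $R_a$ are rational, with poles only where two of the points $x,Y,0,\infty$ meet. Let $\varrho$ be the product of the squared chordal distances between these points. For large $\ep$ we may integrate by parts. Thus $(\cH_M(z)-\prod(z+\la_j))\int\varrho^\ep F\tilde F$ is a finite sum of terms $\ep^k\int R\varrho^\ep F\tilde F$ with $k\ge1$, where $R$ is locally a smooth function divided by a holomorphic one.

After blowing up the diagonals, each integrand is locally a smooth function times $\prod_kw_k^{\alpha_k+\ep m_k}\bar w_k^{\beta_k+\ep m_k}$. The integral continues meromorphically in $\ep$, and a pole at $\ep=0$ requires some $\beta_k$ to be a negative integer. The $\beta_k$ do not depend on $R$. At a collision, $\beta_k>-1$ because $\psi_\la^g$ converges. At $0$ and $\infty$, $\beta_k$ is not real for generic $\la$. Setting $\ep=0$ proves the claim for generic $\la$, and hence for all $\la$. The conjugate equation is proved in the same way.
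\end{proof}

\subsection{The Parseval formula}
Let $n=M-1$, $\cH':=\partial_z\cH_M(z)|_{z=0}$ and $\cL:=(-1)^n\cH'\bar\cH'$. By Lemma \ref{diff},
\begin{equation}\label{Leig}
\cL\psi^g_{(\la_1,\dots,\la_n,0)}=\prod_{j\le n}|\la_j|^2\,\psi^g_{(\la_1,\dots,\la_n,0)}.
\end{equation}
Let $\cK(x,x'):=\int_{G^n}\Cc(x,y)^g\Cc(x',y)^{\bg}dy$, on which $\cL$ acts in the variable $x$.

\begin{lem}\label{step}
Let $\varphi\in C_c^\infty(G^M_{\rm reg})$. The push-forward of $\varphi(x)\bar\varphi(x')\cL\cK\,dx\,dx'$ by $q=\prod x_j/\prod x_j'$ is an integrable function on $G$. It is continuous at $q=1$, with value $M\|\varphi\|_2^2$.
\end{lem}
\begin{proof}
\emph{Step 1: a determinant.} Let $\tilde P(y)=\prod(y-x_i')$, and $\xi_a(y)=y^a/P(y)$ for $1\le a\le n$. From \eqref{jack} and the definition of $\cH_n(0)$,
\[
\cH'\mathsf c^g=(-g)^nV(x)^gV(y)^{g-1}\det[\xi_a'(y_j)]\prod_jy_j^gP(y_j)^{\bg}.
\]
Define $\cK_\ep$ by replacing each factor $|\tilde P(y_j)|^{-2\bg}$ in $\cK$ by $w_\ep(y_j)$, where
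\[
w_\ep(y):=|\tilde P(y)|^{2\ep-2\bg}(1+|y|^2)^{-M\ep}.
\]
Then $\cK_\ep\to\cK$ in $L^1_{\rm loc}$ as $\ep\to0$. For large $\ep$, Andr\'eief's formula gives
\begin{equation}\label{andr}
\cL\cK_\ep=(-g^2)^n|V(x)|^{2g}|V(x')|^{2\bg}\det\Big[\int\xi_a'\,\overline{\xi_b'}\,|P|^{2\bg}w_\ep\frac{d^2y}\pi\Big].
\end{equation}
At $y=x_i$ the integrals are finite parts, defined by analytic continuation in the exponent of $P$. The $\xi_a$ span the functions $\sum c_i/(y-x_i)$ with $\sum c_i/x_i=0$. By the Cauchy--Binet formula, the determinant in \eqref{andr} equals
\begin{equation}\label{border}
-\Big|\frac{\prod x_i}{V(x)}\Big|^2\det\begin{pmatrix}I&u\\u^*&0\end{pmatrix},\qquad u_i=\frac1{x_i},\quad I_{ij}=\int\frac{|P|^{2\bg}w_\ep}{(y-x_i)^2(\bar y-\bar x_j)^2}\frac{d^2y}\pi .
\end{equation}

\emph{Step 2: singularities.} Locally, label the points so that $x_i'$ can only approach $x_i$, and put $\delta_i=x_i'-x_i$. The entry $I_{ij}$ is continuous in $(\ep,\delta_k)$ for $k\ne i,j$. If $i\ne j$, it is at most logarithmic in $\delta_i$ and $\delta_j$. A Taylor expansion at $x_i$, scaling and the beta integral give
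\[
I_{ii}=\gamma(-g)\gamma(g+\ep)\gamma(1-\ep)|\delta_i|^{2\ep-2}f_i+O(|\delta_i|^{-1})\qquad(\ep\text{ small}).
\]
Here $f_i$ is smooth, and equals $1$ when $\ep=0$ and $x'=x$. So the right side of \eqref{andr} is locally integrable, and the identity extends analytically to all $\ep>0$. As $\ep\to0$, the first term of $I_{ii}$ tends to $-\pi g^{-2}f_i$ times the Dirac mass at $\delta_i=0$.

Hence $\cL\cK$ is a sum over the sets $S$ with $|S|\le n$ of Dirac masses in the $\delta_i$, $i\in S$, times a function $m_S$. Each $m_S$ is bounded by a sum of products of logarithms and of at most $n-|S|$ distinct factors $|\delta_j|^{-1}$, $j\notin S$. On a level set of $q$, any $n$ of the $\delta_j$ can be used as coordinates. The $m_S$ are therefore uniformly integrable on these level sets, and the push-forward is continuous at $1$.

\emph{Step 3: the value at $q=1$.} If $|S|=n$, then $x'=x$. By \eqref{andr} and \eqref{border}, the corresponding term is exactly the Dirac mass for the Haar measure. There are $M$ such sets, which give $M\|\varphi\|^2_2$.

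Suppose $|S|<n$. Then $m_S$ is a multiple of the determinant in \eqref{andr}, taken at $\ep=0$ for the points outside $S$. For those points $P(0)=\tilde P(0)$, and almost everywhere $P$ and $\tilde P$ have no common root. So $\xi=\tilde P/P-1$ is a nonzero combination of the $\xi_a$. The function
\[
\xi'\,\overline{\xi_b'}\,|P/\tilde P|^{2\bg}=g^{-1}\partial_y\big((\tilde P/P)\,|P/\tilde P|^{2\bg}\,\overline{\xi_b'}\big)
\]
has finite-part integral zero for every $b$. Thus $m_S=0$.
\end{proof}

Write $\hat f(\la):=\int f\psi^g_\la\,dx$ when $f\psi^g_0$ is integrable.

\begin{prop}\label{pars}
For such $f$ in $L^2(G^M)$, we have $\|f\|_2^2=\int|\hat f|^2\bmu_g\,d\la$.
\end{prop}
\begin{proof}
By density it suffices to treat $\varphi\in C_c^\infty(G^M_{\rm reg})$. We argue by induction on $M$, the case $M=1$ being classical. The Fourier transform at $\nu$ of the function in Lemma \ref{step} is
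\[
\int_{G^n}\Lambda^g(0)^{\sf t}\cL^{\sf t}(\chi_\nu\varphi)\ \overline{\Lambda^{\bg}(0)^{\sf t}(\chi_\nu\varphi)}\,dy .
\]
Both factors are in $L^2$ by Lemma \ref{power}. By the induction hypothesis, \eqref{Leig} and Lemma \ref{eigen}, this equals
\[
\int_{\hat G^n}\bmu_g(\la',\nu)\,|\hat\varphi(\la',\nu)|^2d\la'\ge0 .
\]
A function with nonnegative Fourier transform that is continuous at $1$ equals there the integral of its transform. This gives the formula.
\end{proof}

\begin{lem}\label{refl}
For $2M-1$ distinct points $z$,
\[
\int_{G^M}\Delta(y)^{2g}\Pi(y,z)^{-g}\chi_\nu(y)\,dy=k_g(\nu)\chi_\nu(z)\int_{G^{M-1}}\Delta(y)^{2g}\Pi(y,z)^{-g}\chi_{-\nu}(y)\,dy .
\]
\end{lem}
\begin{proof}
The claim is that $Q\Lambda^g(\nu)$ and $k_g(\nu)\Lambda^g(\nu)Q$ have the same kernel. By Lemma \ref{eigen}, they agree on every $\psi^g_{\la'}$. If $\varphi\in C_c^\infty(G^{M-1}_{\rm reg})$, then $\hat\varphi$ decays faster than any power by Lemma \ref{diff}. So $\varphi=\int\hat\varphi(\la')\psi^g_{-\la'}\bmu_g\,d\la'$, with absolute convergence, and the operators agree on $\varphi$.
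\end{proof}

\section{The exact formula}\label{secexact}
We fix $N$. Until the last step, $g$ is small depending on $N$. Put $\Psi^g_\la:=\Delta^{-g}\psi_\la^g$. The second identity of Lemma \ref{eigen} reads
\begin{equation}\label{Qeig}
\int\Pi(x,z)^{-g}\Delta(z)^{2g}\chi_\alpha(z)\Psi^g_\la(z)\,dz=\chi_\alpha(x)\prod_jk_g(\la_j+\alpha)\,\Psi^g_\la(x).
\end{equation}
For small $g$, the singularities of these integrands lie in a high $L^p$ space. Hence $\Psi^g_\la$, formula \eqref{Qeig} and Lemma \ref{refl} extend by continuity to coinciding points.

\subsection{The three ends}
Let $\ell=g$ for an end S or F, and $\ell=\bg$ for an end L. For $0<a<\ell$ and $t\in G$, let $\phi(x)=\prod_j|x_j|^{2a}|1-x_j/t|^{-2\ell}$. Define on $G^{2N}$
\begin{gather*}
h_{\rm S}(y):=\phi(y)^{1/2},\qquad h_{\rm F}(y):=\sum_{y=u\sqcup v,\ |u|=N}\Cc(u,v)^g\phi(u),\\
h_{\rm L}(y):=\Delta(y)^g\int_{G^N}\Delta(u)^{4g}\Pi(u,y)^{-2g}\phi(u)\,du .
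\end{gather*}
These functions are in $L^2$ by Lemma \ref{power}. Indeed, (ii) holds because $\int h^2$ is an integral over a neutral system and $\phi$ decays at $0$ and $\infty$. For small $g$, (i) is in doubt only for $t$ together with $k$ long particles, and its left side is then at least $kg$.

\begin{lem}\label{ends}
For each of the three ends,
\[
\hat h(\la)=|t|^{2Na}\chi_{\la_1+\dots+\la_{2N}}(t)\sqrt{\frac{\bmu_\ell(\la)}{\bmu_g(\la)}}\ \prod_jw(\la_j)\prod_{i<j}B_{\ell,a}(\la_i+\la_j),
\]
where $w_{\rm S}=B_{g/2,a/2}$, $w_{\rm F}=k_g$ and $w_{\rm L}=\gamma(g)\gamma(1-2g)^{1/2}k_g$.
\end{lem}
\begin{proof}
By scaling we may take $t=1$. It suffices to treat $a=\ell/2+2is$ with $s$ real, for which $\phi=\Pi(\cdot,1)^{-\ell}\chi_{2is}$. Indeed, at $\la=0$ the result is the characteristic function of a positive measure. Its analytic continuation then shows that the integral converges for $0<\operatorname{Re}a<\ell$. Below, $\la'$ denotes $\la\in\hat G^M$ without its last entry.

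\emph{Short end.} Let $S(\la):=\int_{G^M}\Pi(y,1)^{-g/2}\psi^g_\la(y)\,dy$. Write $\psi^g_\la=\Lambda^g(\la_M)\psi^g_{\la'}$, with integration variables $z$. Apply Lemma \ref{refl} to $y$, with coupling $g/2$ and the points $(z,z,1)$. Then integrate over $z$ by \eqref{Qeig}. We get
\[
S(\la)=k_{g/2}(\la_M)\prod_{j<M}k_g(\la_j+\la_M)\,S(\la').
\]
Since $\hat h_{\rm S}(\la)=S(\la+is)$, the claim follows.

\emph{Fork.} Here $g\in(0,1)$ may be arbitrary. For $m'\in\{m,m-1\}$ and $M=m+m'$, let
\[
J^g_{m,m'}(\alpha;\la):=\int_{G^m\times G^{m'}}\Delta(u)^{2g}\Delta(v)^{2g}\Pi(u,1)^{-g}\chi_\alpha(u/v)\Psi^g_\la(u,v)\,du\,dv .
\]
Expand $\Psi^g_\la$ in the same way. If $m'=m$, apply Lemma \ref{refl} to $v$ with the points $z$. If $m'=m-1$, apply it to $u$ with the points $(z,1)$. After \eqref{Qeig}, we obtain
\begin{align*}
J^g_{m,m}(\alpha;\la)&=\prod_{j\le M}k_g(\la_j-\alpha)\,J^g_{m,m-1}(\la_M;\la'),\\
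J^g_{m,m-1}(\alpha;\la)&=\prod_{j\le M}k_g(\la_j+\alpha)\,J^g_{m-1,m-1}(-\la_M;\la').
\end{align*}
So for $M=2N$,
\begin{equation}\label{fork}
J^g_{N,N-1}(\la_M;\la')=\prod_{i<j}k_g(\la_i+\la_j).
\end{equation}
Since $\hat h_{\rm F}(\la)=J^g_{N,N}(is;\la+is)$, the claim follows.

\emph{Long end.} By \eqref{Qeig}, $\hat h_{\rm L}(\la)=\prod_jk_g(\la_j)\,L(\la+is)$, where
\[
L(\la):=\int\Delta(u)^{4g}\Pi(u,1)^{-\bg}\Psi_\la^g(u,u)\,du .
\]
Let $M=2N$, $\la''=(\la_1,\dots,\la_{M-2})$, $\tilde\la=(\la'',\la_M)$ and $\delta=\la_{M-1}-\la_M$. Using $\psi^g_{\la'}=\bom_g(\la')\Lambda^{\bg}(\la_{M-1})\psi^{\bg}_{\la''}$,
\[
\Psi^g_\la(u,u)=\bom_g(\la')\chi_{2\la_M}(u)\iint\frac{\Delta(y)\chi_\delta(y)}{\Pi(y,u)^{2g}\Pi(y,z)^{\bg}}\,\Delta(z)^{\bg}\chi_{-\la_{M-1}}(z)\psi^{\bg}_{\la''}(z)\,dy\,dz .
\]
Apply Lemma \ref{BF} to $y$, with $b=g$ and $N-1$ new variables $v$. The integral over $z$ then rebuilds $\Psi^g_{\tilde\la}(u,v)$. With $C:=(\gamma(g)^2\gamma(1-2g))^N$, we find
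\[
\Psi^g_\la(u,u)=C\,\frac{\bom_g(\la)}{\bom_g(\tilde\la)}\,\Delta(u)^{1-4g}\int\Delta(v)\Pi(u,v)^{2g-1}\chi_{\la_{M-1}}(u/v)\Psi^g_{\tilde\la}(u,v)\,dv .
\]
Insert $\Psi^g_{\tilde\la}=\bom_g(\tilde\la)\Delta^{1-2g}\Psi^{\bg}_{\tilde\la}$. The factor $\Pi(u,v)$ cancels, leaving
\[
L(\la)=C\,\bom_g(\la)\,J^{\bg}_{N,N-1}(\la_{M-1};\tilde\la).
\]
We conclude by \eqref{fork}, since $\bom_g^2=\bmu_{\bg}/\bmu_g$.
\end{proof}

\subsection{Proof of Theorem \ref{exact}}
Let $h$ be the function of the right end, with parameters $\ell$, $a$ and $t=1$. Let $h_0$ be that of the left end, with parameters $\ell_0$, $a_0=\ep$ small, and $|t|>2$. Let $n$ be $r$ minus the number of ends that are not short.

In a neutral system, $\prod_{a<b}D(x_a,x_b)^{e_a\cdot e_b}\prod dx_a$ is the measure in \eqref{defZ} with activities $|x|^{-2t_i}/\pi$. Comparing exponents, $Z^t:=\int h_0\,Q^nh\,dy$ is therefore $Z_N[z]$ with the additional factor $\phi_0$ on species $0$ (or $\phi_0^{1/2}$ for a short end). By Proposition \ref{pars} and Lemma \ref{eigen},
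\begin{equation}\label{Zt}
Z^t=\int_{\hat G^{2N}}\bmu_g(\la)\,\hat h_0(\la)\,\hat h(-\la)\prod_jk_g(\la_j)^n\,d\la,
\end{equation}
and the integral converges absolutely. We let $t\to\infty$ and then $\ep\to0$.

\emph{Step 1: the left side.} On the set where all particles of species $0$ satisfy $|x_a|\le|t|/2$, dominated convergence applies. The indicator of the complement is at most $\sum_a(2|x_a|/|t|)^\eta$. For small $\eta$, power counting shows that the resulting integral is finite even after integration over $|t|>2$ against the Haar measure. So it tends to $0$ along a sequence $t\to\infty$. Along that sequence, the double limit of $Z^t$ is $Z_N[z]$.

\emph{Step 2: shifting contours.} We continue the integrand of \eqref{Zt} analytically in the $s_j$, and move $\la_1,\la_2,\dots$ in turn to the left by $2\ep$. We meet simple poles at $\la_i+\la_j=-\ep$, with residue $1$ for the factor $B_{\ell_0,\ep}$. If the left end is short, we also meet simple poles at $\la_j=-\ep/2$. The integrand has a double zero at $\la_i=\la_j$. Once a residue has been taken, this zero cancels all poles between the variables involved and the remaining ones, as well as any second pole at $-\ep/2$. When we take a residue at $\la_i+\la_j=-\ep$, we leave $\la_j$ on its contour.

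The shifts are legitimate. By Stirling's formula, on all these contours the integrand is bounded, up to the power of $|t|$, by one product $\mathcal M$ of powers of $1+|\la_j|$ and $1+|\la_i\pm\la_j|$. On the original contour it is at least a constant times $\mathcal M\prod\min(1,|\la_i-\la_j|^2)$. Since $\mathcal M$ varies by a bounded factor on unit boxes, it is integrable, both on $\hat G^{2N}$ and on the subspaces where some pairs satisfy $\la_i=-\la_j$.

The dependence on $t$ is through $|t|^{2N\ep}\chi_{\sum\la_j}(t)$. At most one variable sits at $-\ep/2$, and $2N$ is even. So every term that is not a complete pairing contains a fully shifted variable, and is $O(|t|^{-3\ep})$. There are $(2N)!/(2^NN!)$ complete pairings. They are all equal and do not depend on $t$.

\emph{Step 3: the paired terms.} Write the pairs as $-\ep/2\pm\nu_j$, move the $\nu_j$ back to $\hat G$, and let $\ep\to0$. The definitions give
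\[
\mu_{\ell_0}(\nu)B_{\ell_0,0}(\nu)B_{\ell_0,0}(-\nu)=1,\qquad\mu_\ell(\nu)B_{\ell,a}(\nu)B_{\ell,a}(-\nu)=K(\nu),\qquad B_{\ell,a}(0)=c .
\]
Applying the first two identities at $\nu=\nu_i\pm\nu_j$, we obtain $Y_N[\ba,W]$ with
\begin{equation}\label{defW}
W(\nu):=\sqrt{\mu_{\ell_0}(2\nu)\mu_\ell(2\nu)}\ |w_0(\nu)|^2\,|w(\nu)|^2\,k_g(\nu)^{2n},
\end{equation}
where $w_0$ is taken at $a_0=0$. The square root has a double zero at $\nu=0$, and $|w_0|^2$ has a double pole there exactly when the left end is short. At infinity, $k_g^2\sim\gamma(\bg)^2|\nu|^{-4\bg}$, and an end S, F or L contributes respectively
\[
4^{\bg}\gamma(g)\gamma(1-\tfrac g2)^2|\nu|^{-2},\qquad4^{\bg}\gamma(\bg)|\nu|^{-2\bg},\qquad4^g\gamma(\bg)\gamma(1-2g)|\nu|^{2g-4\bg}.
\]
Since $\gamma(g)\gamma(\bg)=1$, this gives the stated asymptotics.

\emph{Step 4: all temperatures.} Keep $a/\ell$ fixed. The integrand of $Z_N[z]$ is the exponential of an affine function of $g$, and the integral is finite in the whole range by Proposition \ref{lda}. So $Z_N[z]$ is analytic there. In $Y_N$, write $|\Gamma(b|\nu)|^2=\Gamma(b|\nu)\Gamma(b|{-\nu})$ and continue to complex $g$ near the range. Locally uniformly, $K$ is bounded and $W=O((1+|\nu|)^{-2\operatorname{Re}H})$. So $Y_N$ is analytic too, and the identity extends.\qed

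\section{The thermodynamic limit}\label{secthermo}
We prove Proposition \ref{lda}. This section does not use Sections \ref{secsuth} and \ref{secexact}.

\subsection{Dyadic bounds}\mbox{}

\para{Fixed charges.}
We write the activities \eqref{cone} as $z_i=w_i\prod_{\xi\in F}|x-\xi|^{2e_i\cdot q_\xi}$, with a finite set $F\supset\{0,1\}$ and vectors $q_\xi$ such that:
\begin{enumerate}
\item[(F1)] $|e+q|\ge|q|$ for every integer combination $e$ of the $e_i$, when $q$ is one of the $q_\xi$ or their sum;
\item[(F2)] $w_i|x-\xi|^{2t_i}$ is comparable to a positive power of $|x-\xi|$ near each $\xi\in F$, and $w_i|x|^{2t_i}$ to a negative power of $|x|$ near $\infty$.
\end{enumerate}
Take $q_0$ small, with $e_i\cdot q_0<0$ for $i<r$. Take $q_1=0$ if the right end is short. If it is long, take $q_1=-c_1\sqrt g\,\varepsilon_r$ with $c_1$ slightly above $1/2$; then (F1) holds because the coordinates of $e/\sqrt g$ have even sum. Finally, add small charges at further points so that the total is $-q_0$. Note that $\zeta=\prod w_i^{n_i/H}$. For $z_i=\1_\Omega$ we take $F=\emptyset$.

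For a neutral configuration and a kernel $k$, put
\[
\cU(k):=\sum_{a\ne b}e_a\cdot e_b\,k(x_a,x_b)+2\sum_{a,\xi}e_a\cdot q_\xi\,k(x_a,\xi),\qquad\Sigma:=\sum_a|e_a|^2=-\cU(1).
\]
The integrand of $Z_N[z]$ is $e^{\cU(\log|x-y|)}\prod w_a(x_a)$.

\para{A random grid.}
Take a random dyadic grid, with squares of all sizes, whose law is invariant under similarities. Let $\rho_S$ be the side of the square $S$, and $e(S)$, $q(S)$ its mobile and fixed charges. Let $d(x,y)$ be the side of the smallest square containing $x$ and $y$. By invariance, $\E\log d(x,y)=\log|x-y|+c_0$. Given that $\rho$ is a side, $x$ and $y$ share a square of side $\rho$ with probability $\hh(|x-y|/\rho)$, where
\[
\hh(s):=\frac1{2\pi}\int_0^{2\pi}(1-s|\cos\alpha|)_+(1-s|\sin\alpha|)_+\,d\alpha .
\]
This function is convex, compactly supported, polynomial on $[0,1]$, and positive definite on the plane.

Let $\theta_S\in[0,\frac12]$ depend only on $\rho_S$ and be summable over the generations. For particles in $S$, define
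\[
B_S:=\prod_{a<b}\Big(\frac{d(x_a,x_b)}{\rho_S}\Big)^{2e_a\cdot e_b}\prod_{S'\subsetneq S}2^{\theta_{S'}|e(S')|^2},\qquad
\Xi_S(y):=\sum_\bk\frac{y^\bk}{\bk!}\int_{S^{|\bk|}}B_S\prod_a\frac{d^2x_a}{\rho_S^2}.
\]

\begin{lem}\label{hier}
We have $\log\Xi_S(y)\le C\sum_i(y_i+y_i^{1/t_i})$, where $C$ depends only on the gas and on the sum of $\theta$ over the generations below $S$. This remains true if the interaction is changed inside the squares of one generation, provided these squares satisfy such a bound.
\end{lem}
\begin{proof}
$\Xi_S$ is the fourth power of the series of a child, with the term $\bk$ multiplied by $4^{-\sigma(\bk)}2^{\theta|e_\bk|^2}$. By Lemma \ref{stab}, for $\bk\ne0$ this factor is at most each of
\[
\tfrac14\,2^\eta(4^\theta2^{-\eta})^{|\bk|}\qquad\text{and}\qquad\prod_i4^{-k_it_i}.
\]
Let $f(y)=\Xi_S(y,\dots,y)-1$. The first bound gives $1+f(4^{-\theta}y)\le\exp(2^\eta f_{\rm child}(2^{-\eta}y))$. Since $e^s\le1+s+s^2$ on $[0,1]$, this recursion preserves the inequality $f\le\alpha y+\alpha'y^2$ on $[0,\alpha/\alpha']$, provided $\alpha'\ge4\alpha^2/(1-2^{-\eta})$. We start it from the modified generation, or from free particles at a depth tending to infinity, using Fatou's lemma. This proves the claim for small $y$.

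For large $y$, the second bound gives $\Xi_S(y)\le\Xi_{\rm child}((4^{-t_i}y_i)_i)^4$. Iterate until the activities are small or the modified generation is reached. This takes $j$ steps with $4^j\le C\max y_i^{1/t_i}$.
\end{proof}

Since $\log_2d(x,y)$ counts, up to sign and a constant, the squares containing $x$ and $y$, we have for any large side $\rho$
\[
\cU(\log_2d)=-\Sigma\log_2\rho-\sum_{\rho_S<\rho}\Big(|e(S)+q(S)|^2-|q(S)|^2-\sum_{x_a\in S}|e_a|^2\Big).
\]
Let $\cW$ be a family of disjoint squares of the grid that avoid $F$ and contain all the particles. For each square that is not strictly inside a member of $\cW$, we drop $|e(S)+q(S)|^2-|q(S)|^2$. By (F1) this term is nonnegative, unless $S$ contains at least two points of $F$ but not all. The number of such squares has finite expectation. Hence
\begin{equation}\label{drop}
e^{\cU(\log d)}\prod_S2^{\theta_S|e(S)+q(S)|^2}\le C_{\rm grid}\prod_{S\in\cW}\Big(B_S\prod_{x_a\in S}\rho_S^{-|e_a|^2}\Big),\qquad\E\log C_{\rm grid}<\infty .
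\end{equation}
Multiply each $w_i$ by $L^{t_i}$, which multiplies $Z_N$ by $L^{HN}$. Then integrate, and sum over all particle numbers. The right side of \eqref{drop} gives at most
\[
C_{\rm grid}\prod_{S\in\cW}\Xi_S\big((L^{t_i}y_{S,i})_i\big),\qquad y_{S,i}:=\rho_S^{2t_i}\sup_Sw_i .
\]

We take for $\cW$ the \emph{Whitney squares}, that is, the maximal squares with $\rho_S\le\operatorname{dist}(S,F)$. If $F=\emptyset$, we take one generation. By (F2), the sums $\sum_S(y_{S,i}+y_{S,i}^{1/t_i})$ converge, uniformly in the grid. Now use H\"older's inequality in the form
\begin{equation}\label{holder}
\log\int e^{\E X}\le\E\log\int e^X,
\end{equation}
with $\theta=0$ and $L$ proportional to $N$. We find that $Z_N[z]$ is finite and $NZ_N[z]^{1/HN}$ is bounded. In the same way, let $B$ be a small disc centred at $\xi\in F$, and let $z'$ be either $w_i\1_B$ or $w_i|x-\xi|^{2e_i\cdot q_\xi}\1_B$. Then
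\begin{equation}\label{crude}
\limsup_{L\to\infty}\frac1L\log\sum_NL^{HN}Z_N[z']\le C\sum_i\int_{4B}w_i^{1/t_i}.
\end{equation}

\subsection{Lower bound, and uniform activities}
By Newton's theorem, a neutral system in a disc, rotated at random about the centre, has mean interaction zero with everything outside the disc. By Jensen's inequality, for disjoint discs $B_j$ outside $\Omega$,
\begin{equation}\label{super}
Z_{N_0+\sum N_j}[\1_{\Omega\cup\bigcup B_j}]\ge Z_{N_0}[\1_\Omega]\prod_jZ_{N_j}[\1_{B_j}].
\end{equation}
By scaling, $p_N:=\frac{HN}{e|B|}Z_N[\1_B]^{1/HN}$ does not depend on the disc $B$. Let $p:=\limsup p_N$, which is finite.

Given $\ep$, choose $N_1\ll\dots\ll N_J$ with $p_{N_j}\ge p-\ep$ and $J$ large. For large $N$, we can pack all but a fraction $\ep$ of $\Omega$ with discs of areas $N_j|\Omega|/N$, since each size fills a fixed proportion of what the larger sizes leave \cite{LL}. Put $N_j$ neutral units in each such disc. Put the $O(\ep N)$ remaining units one by one in discs of area of order $1/N$, inside a small square reserved for them. Then \eqref{super} gives
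\[
\liminf N Z_N[\1_\Omega]^{1/HN}\ge ep|\Omega|/H .
\]
The same packing with single units shows $p>0$. For the activities \eqref{cone}, pack finitely many small squares on which the $z_i$ are almost constant, with numbers of units proportional to $\int\zeta$. This gives the lower bound in Proposition \ref{lda}.

For the upper bound with $z_i=\1_\Omega$, embed $\Omega$ in a disc, pack the complement at the same density, and use \eqref{super}. It remains to prove the upper bound for \eqref{cone}.

\subsection{Upper bound}
We first remove the neutrality constraint in a square.

\begin{lem}\label{neutral}
Let $S$ be a square of side $\rho$ centred at $x_S$, and $A=\{\rho<|x-x_S|<(1+\ep)\rho\}$ with $\ep<1$. Assume that the $\log z_i$ are integrable on $A$. For every $C_0$, as $L\to\infty$,
\[
\sum_\bk(2\rho)^{-|e_\bk|^2}e^{C_0|e_\bk|}L^{\sum k_it_i}Z_\bk[z\1_S]\le e^{O(\log^2L)}\sum_NL^{HN}Z_N[z\1_{S\cup A}].
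\]
\end{lem}
\begin{proof}
Let $N$ be minimal with $\bk':=N\bn-\bk\ge0$. Then $|\bk'|\le C(1+|e_\bk|)$. Add $\bk'$ independent uniform particles in $A$. Jensen's inequality and Newton's theorem give
\[
Z_N[z\1_{S\cup A}]\ge Z_\bk[z\1_S]\,((1+\ep)\rho)^{-|e_\bk|^2}C^{-|\bk'|}/\bk'!\,.
\]
It remains to sum $(\frac{1+\ep}2)^{|e_{\bk'}|^2}e^{C_0|e_{\bk'}|}C^{|\bk'|}\bk'!$ over $\bk'$, which converges.
\end{proof}

\emph{Step 1: a hybrid kernel.} Fix a large $J$, and let $\log R$ be uniform on $[-2J,-J]$. Call \emph{cells} the squares of the grid with side in $(R/2,R]$. Let $d_R(x,y)=|x-y|/2$ if $x,y$ lie in the same cell, and $d_R=d$ otherwise. Given $R$, the two points share a cell with probability $\hh_1(|x-y|/R)$, where $\hh_1(s)=\int_1^2\hh(us)\,du/(u\log2)$. It follows that, given $R$,
\[
\E\log d_R(x,y)=\log|x-y|+c_0+\beta(|x-y|/R),
\]
where $\beta$ has compact support, $\beta(0)=-c_0-\log2$, and $\beta'(s)=-\hh_1'(s)\log(2/s)$.

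The planar Laplacian of $\beta$ has locally bounded variation away from $0$. Near $0$ it is $O(s^{-1}|\log s|)$, with gradient $O(s^{-2}|\log s|)$. So its $L^1$ modulus of continuity is $O(\ep^{1/2})$, and $|\xi|^2|\hat\beta(\xi)|\le C\min(|\xi|^2,|\xi|^{-1/2})$. The average $\bar\beta$ of $\beta(\cdot/R)$ over $R$ therefore satisfies
\[
|\xi|^2|\hat{\bar\beta}(\xi)|\le\frac CJ\,m(\xi),\qquad m(\xi):=\min\big(|\xi|^2,1,(e^{-2J}|\xi|)^{-1/2}\big).
\]

Take $\theta(\rho)=\frac12\min(1,(e^{2J}\rho)^{1/2})\1_{\rho\le1}$, and let
\[
\alpha(x-y):=\log2\ \E\sum_S\theta_S\1_{x,y\in S}=\int\theta(\rho)\,\hh(|x-y|/\rho)\frac{d\rho}\rho .
\]
Keeping only the $\rho$ of order $\min(1,1/|\xi|)$, we get $|\xi|^2\hat\alpha(\xi)\ge m(\xi)/C$. Thus $(1-\delta)\bar\beta+\delta\alpha$ is positive definite for some $\delta=O(1/J)$. Testing it against all the charges, mobile and fixed, gives
\begin{multline}\label{hybrid}
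\cU(\log|x-y|)\le(1-\delta)\,\E\big[\cU(\log d_R)-\Sigma\log2\big]\\
+\delta\,\E\Big[\cU(\log d)+c_0\Sigma+\log2\sum_S\theta_S|e(S)+q(S)|^2\Big]+O_J(1).
\end{multline}
We apply \eqref{holder} to this mixture, with activities $L^{t_i}w_i$ and $L=HN/(p\int\zeta)$.

\emph{Step 2: the second term.} We use \eqref{drop}. By subdividing a Whitney square down to side $e^{-2J}$, Lemma \ref{hier} gives
\[
\limsup_{L\to\infty}L^{-1}\log\Xi_S\big((L^{t_i}y_{S,i})_i\big)\le C\sum_iy_{S,i}^{1/t_i},
\]
with $C$ independent of $J$. The same lemma, with a constant depending on $J$, dominates the sum over $S$. So this term contributes at most $C\delta N+o(N)$.

\emph{Step 3: the first term.} We argue as in \eqref{drop} with $\theta=0$. We use the Whitney squares that are unions of cells, and the boundedly many remaining cells. The latter lie within $O(R)$ of $F$. A cell of side $\rho$ holding $\bk$ particles has the weight
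\[
(2\rho)^{-|e_\bk|^2}\prod_{a<b}|x_a-x_b|^{2e_a\cdot e_b},
\]
times $\prod_a(|x_a-\xi|/2\rho)^{2e_a\cdot q_\xi}$ if it contains a point $\xi\in F$. By Lemma \ref{neutral} and \eqref{crude}, the remaining cells contribute $Lo_J(1)+o(L)$, where $o_J(1)\to0$ as $J\to\infty$.

For any other cell $S'$, we use Lemma \ref{neutral} and the uniform case of Proposition \ref{lda}. They bound the logarithm of its partition function by
\[
L\,p\,|S'|\prod_i(\sup_{S'}w_i)^{n_i/H}+o(L).
\]
In particular, cells satisfy the hypothesis of Lemma \ref{hier}, which dominates the sum over the Whitney squares uniformly in the grid. Inside each Whitney square we drop the interactions between cells. By dominated convergence, the first term contributes at most $L(p\int\zeta+o_J(1))+o(L)$.

Altogether, $\log(L^{HN}Z_N[z])\le HN+No_J(1)+o(N)$. Letting $J\to\infty$ ends the proof of Proposition \ref{lda}.\qed

\section{The dual gas}\label{secdual}
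We prove Proposition \ref{dual}. Put $A=a_1a_2a_3$, $b^2=8NA/H$ and $v=-\log K$. Malmst\'en's formula for $\log\Gamma$ and the relation $\sum a_j=1$ give
\begin{equation}\label{vform}
v(\tfrac m2+is)=\int_\R\frac{\Theta(\tau)}{|\tau|}e^{-|m\tau|/2+is\tau}d\tau,\qquad\Theta(\tau):=\frac{\prod_j(1-e^{-a_j|\tau|})}{1-e^{-|\tau|}},
\end{equation}
and $\Theta(\tau)\sim A\tau^2$ at $0$. Also $v(is)=-2\log(c|s|)+o(1)$ as $s\to0$, and $v\to0$ at infinity. We will use two classical integrals of the Bessel function $J_0$:
\begin{equation}\label{bessel}
\int_\R\frac{(1-J_0(\tau))^2}{|\tau|^3}d\tau=\frac12,\qquad\int_0^\infty\frac{1-J_0(b\tau)}\tau e^{-\zeta\tau}d\tau=\log\frac{\zeta+\sqrt{\zeta^2+b^2}}{2\zeta}.
\end{equation}

\subsection{Lower bound}
Let $\rho(s)=\frac4{\pi b^2}\big(\sqrt{b^2-s^2}-|s|\arccos\frac{|s|}b\big)$ on $[-b,b]$. This probability density satisfies
\[
\hat\rho(\tau)=\frac{4(1-J_0(b\tau))}{b^2\tau^2},\qquad\int\log(s^2)\rho(s)\,ds=\log\frac{b^2}4-2 .
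\]
Let $T:[0,1]\to[-b,b]$ be its quantile function. We restrict \eqref{defY} to $\nu_j=\pm(\frac12+iT(\theta_j))$, and the choice of signs cancels $2^N$.

We apply Jensen's inequality with the $\theta_j$ drawn from the circular unitary ensemble. Its density is $\frac1{N!}\prod_{i<j}|2\sin\pi(\theta_i-\theta_j)|^2$. Its pair correlation is $N^2-NF_N(\theta-\theta')$, where $F_N$ is the Fej\'er kernel. Put
\[
\mathcal V(\theta,\theta'):=v\big(iT(\theta)-iT(\theta')\big)+v\big(1+iT(\theta)+iT(\theta')\big)+2\log|2\sin\pi(\theta-\theta')| .
\]
We obtain
\[
\log Y_N\ge N\int\log W(\tfrac12+is)\rho\,ds-\frac{N^2}2\iint\mathcal V+\frac N2\iint\Big(\mathcal V+2\log\frac{c\,T'(\theta)}{2\pi}\Big)F_N .
\]
The first term is $HN(2-\log\frac{b^2}4)+o(N)$. By \eqref{vform} and \eqref{bessel},
\[
\frac{N^2}2\iint\mathcal V=\frac{N^2}2\int\frac{\Theta(\tau)}{|\tau|}(1+e^{-|\tau|})\hat\rho(\tau)^2d\tau\sim\frac{8N^2A}{b^2}=HN .
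\]
In the last term, $|\theta-\theta'|$ is typically of order $1/N$, so $T(\theta)-T(\theta')\to0$ and the bracket tends to $0$ in probability. It is bounded below by $C\log\operatorname{dist}(\theta,\{0,1\})-C$, because $T'/b$ has only power singularities, at the endpoints. By Fatou's lemma this term is at least $-o(N)$. Thus $\log Y_N\ge HN\log(4e/b^2)-o(N)$, which is the lower bound.

\subsection{Upper bound}\mbox{}

\emph{Step 1: the short-range part.} Let $f$ be the autocorrelation of a continuous piecewise linear function whose moments of order $0$ and $1$ vanish. Normalize it so that $f(0)=1$ and $f$ is supported in $[-1,1]$. Put
\[
u(s):=2\int_0^1f(s/t)\frac{dt}t=\int_\R\frac{\vartheta(\tau)}{|\tau|}e^{is\tau}d\tau,\qquad\vartheta(\tau):=\frac1\pi\int_0^{|\tau|}\hat f .
\]
Then $u$ is bounded below, supported in $[-1,1]$, and $u(s)=-2\log(|s|/l_0)+o(1)$ at $0$ for some $l_0>0$. The function $\vartheta$ increases from $0$ to $1$. It is $O(|\tau|^5)$ at $0$, and $1-\vartheta\asymp|\tau|^{-3}$ at infinity. We need two estimates.

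First, for every interval $I$ and every $n$,
\begin{equation}\label{cue}
\frac1{n!}\int_{I^n}e^{-\sum_{i<j}u(s_i-s_j)}\prod_j\frac{ds_j}{2\pi l_0}\le e^{C(|I|+1)}.
\end{equation}
To see this, periodize $u$ with period $L=|I|+1$, and put $\vartheta_k=\vartheta(2\pi k/L)$. Comparison with $-2\log|2\sin(\pi s/L)|$ at $s=0$ gives $L\exp(-\sum_{k\ge1}(1-\vartheta_k)/k)=2\pi l_0$. Hence the left side is at most
\[
\E\exp\sum_{k\ge1}\frac{1-\vartheta_k}k|\operatorname{Tr}U^k|^2,
\]
where $U$ is a Haar unitary matrix of size $n$. By orthogonality of characters, $\E\prod_k|\operatorname{Tr}U^k|^{2m_k}\le\prod_kk^{m_k}m_k!$ (see \cite{DS}). So the expectation is at most $\prod_k\vartheta_k^{-1}\le e^{CL}$.

Second, let $n$ points have occupation numbers $n_\Delta$ in the unit intervals $\Delta$. Then
\begin{equation}\label{dilute}
e^{-\sum_{i<j}u(s_i-s_j)}\le\prod_\Delta(Cn_\Delta)^{n_\Delta}.
\end{equation}
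Indeed, let $P_\eta$ be the Poisson kernel of the line. The Fourier transform of $\vartheta$ is $2\pi$ times a Dirac mass, plus $O(1/(1+s^2))$. Therefore $u\ge u*P_\eta-C\eta/(1+s^2)$ for $\eta\le2$. Use this with $\eta=\eta_i+\eta_j$, where $\eta_j=1/n_\Delta$ for $s_j\in\Delta$. The errors add up to $O(n)$. By positive definiteness, the remaining sum is at least $-\frac12\sum_ju*P_{2\eta_j}(0)\ge\sum_j\log\eta_j-Cn$, which gives \eqref{dilute}. If the $s_j$ are positive, $n\le N$, and we add the terms $u(s_i+s_j)$, the same proof gives \eqref{dilute} with the extra factor $\prod_j(1+(s_j+1/N)^{-1})$.

\emph{Step 2: the long-range part.} Let $v_0(\frac m2+is):=\1_{m=0}\,u(s/l)$ and $v_1:=v-v_0$. In the coordinates $x=e^{\tau/2+i\theta}$ on $G$, the Fourier transforms are
\[
\hat v=\frac{\Theta(\tau)}{|\tau|}\mathcal P,\qquad\hat v_0=\frac{\vartheta(l\tau)}{|\tau|},\qquad\text{where}\quad\mathcal P:=\frac{1-e^{-|\tau|}}{|1-e^{-|\tau|/2+i\theta}|^2}.
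\]
With $a_*=\min a_j$, we have $|\tau|\hat v\ge(1-e^{-a_*|\tau|})^3(1+e^{-a_*|\tau|})^{-2}$. We take $l$ smaller than a sufficiently small absolute constant times $a_*$. Then $\hat v_1/\hat v$ is bounded below by a constant times $(1+|\tau|)^{-3}$, and it tends to $1$ as $\tau\to0$, uniformly in $\theta$. So $v_1$ is positive definite, continuous and vanishes at infinity. Moreover $v_1(0)=-2\log(c\,l_0l)$.

Fix $\delta\in(0,1)$. For $\nu=\frac m2+is$, put $w=(1+\frac{|m|}2+is)/b$ and
\[
\varphi(\nu):=2(H+\delta)\log\Big|\frac{w+\sqrt{w^2+1}}{2w}\Big|,\qquad\text{so that}\quad\hat\varphi=(H+\delta)\frac{1-J_0(b\tau)}{|\tau|}e^{-|\tau|}\mathcal P
\]
by \eqref{bessel}. Completing the square in Fourier space, for the measure $\sum_j(\delta_{\nu_j}+\delta_{-\nu_j})$, gives
\[
\sum_{i<j}\big(v_1(\nu_i-\nu_j)+v_1(\nu_i+\nu_j)\big)\ge\sum_j\Big(\varphi(\nu_j)-\frac{v_1(0)+v_1(2\nu_j)}2\Big)-\frac14\int_G\frac{\hat\varphi^2}{\hat v_1}.
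\]
By \eqref{bessel}, $\frac14\int\hat\varphi^2/\hat v_1\sim(H+\delta)^2b^2/(8A)=(H+\delta)^2N/H$.

Each particle now carries the measure $We^{v_1(2\nu)/2-\varphi}\,ds/(2\pi l_0l)$. Since $|w+\sqrt{w^2+1}|\ge\max(1,|w|)$, we have for large $N$
\[
We^{v_1(2\nu)/2-\varphi}\le(4/b^2)^He^{2\delta}\,\varpi(\nu),\qquad\varpi:=\min(|w|^\delta,|w|^{-2H}).
\]
Therefore
\begin{equation}\label{reduce}
\log Y_N\le HN\log(4e/b^2)+5\delta N+\log X_N+o(N),
\end{equation}
where $X_N$ is the partition function with interaction $v_0$ and one-particle measure $\varpi\,ds/(2\pi l_0l)$. Using the factor $2^{-N}$, we restrict it to $m\ge0$, with $s>0$ when $m=0$. Different lines $m$ do not interact in $X_N$.

\emph{Step 3: cutting the lines.} Fix a large $R$, depending on $H$ and $\delta$. On each line $1\le m\le2Rb$, we choose an interval with one endpoint in each of $\pm[Rb,2Rb]$. On the line $m=0$, we choose one with endpoints in $[b/R,2b/R]$ and $[Rb,2Rb]$. By the pigeonhole principle, the endpoints can be taken in $2l\Z$ so that in total at most $CNlR/b$ particles lie within $l$ of an endpoint. There are $e^{o(N)}$ possible choices. Removing the interactions across the endpoints costs a factor at most $\exp(CN^2l^2R^2/b^2)$.

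Inside the intervals we use $\varpi\le1$ and \eqref{cue}. After summing over the numbers of particles, this gives $\exp(CR^2b^2/l+o(N))$.

Outside them, $|w|\le3/R$ or $|w|\ge R$, so $\varpi$ is small. We use \eqref{dilute} on the intervals $\Delta$ of length $l$, and sum over the $n_\Delta$. This gives at most
\[
\prod_\Delta\big(1-C\sup_\Delta\varpi\big)^{-1}\le\exp(C_Hb^2/l),
\]
because $H>1$. The extra factor on the line $m=0$ is harmless. It is unbounded only on the first interval, where its integral is $O(\log N)$ while $\varpi=O(b^{-\delta})$.

We conclude that
\[
\log X_N\le C_{H,\delta}\big(A/l+l^2/A\big)N+o(N).
\]
With \eqref{reduce}, this gives a finite bound that does not depend on $W$. Let $U(\ba,H)$ be the infimum of these bounds over $\delta$ and $l$. For $\ba=(\ep,\ep,1-2\ep)$, take $l=\ep^{3/2}$. Then $A/l+l^2/A\to0$ as $\ep\to0$. Since $4e/b^2=eH/(2NA)$, letting $\delta\to0$ proves Proposition \ref{dual}.\qed

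\end{document}
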